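\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bA}{\mathbf{A}}

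\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Moduli of sheaves and projective reduction]{Moduli of semistable sheaves on rigid varieties with projective reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study coherent sheaves on a proper rigid space which has a formal model with projective special fiber. The main theorem says that the semistable sheaves with a given Hilbert polynomial have a proper moduli space, and that this space again has projective reduction. The ground field is arbitrary and the space may be singular. It follows that every component of the Picard variety of a geometrically normal such space is proper with projective reduction. This strengthens a theorem of Li on line bundles on smooth spaces. The proof describes sheaves locally as modules over a noncommutative algebra, which lifts to the valuation ring even when the polarization does not.
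\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A proper rigid space has \emph{projective reduction} if it has a formal model with projective special fiber. Li~\cite{Li} discovered that this condition forces the Picard variety of a smooth proper rigid space to be proper. It has since been studied as a non-archimedean counterpart of the K\"ahler condition \cite{HansenLi,Achinger,Petrov}. Li's argument passes through semistable sheaves on the special fiber, and its outcome is a boundedness statement for line bundles. In this paper we construct the moduli space of semistable sheaves on the generic fiber itself, and we show that it inherits projective reduction.

Let $K$ be a non-archimedean field of any characteristic and residue characteristic. Let $X$ be a proper rigid space over $K$ with a formal model $\cX$ whose special fiber $\cX_0$ carries an ample line bundle $H$. Following Li, we use $H$ to attach Hilbert polynomials to coherent sheaves on $X$. For line bundles our result is the following.

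\begin{thm}\label{picard}
Suppose that $X$ is geometrically integral and has a $K$-point. For every polynomial $P$, the functor of rigidified line bundles with Hilbert polynomial $P$ is represented by a Zariski open subspace $\Pic^P_X$ of a proper rigid space with projective reduction. If $X$ is geometrically normal, then $\Pic^P_X$ is itself proper with projective reduction. In particular, so is $\Pic^0_X$.
\end{thm}

Normality cannot be dropped from the second assertion, as a nodal cubic shows. Here is how the earlier work compares.

\begin{remark}
\leavevmode
\begin{enumerate}
\item Li's main theorem \cite[Theorem 1.3]{Li} says that, for smooth $X$ and $P=P_{\cO_X}$, this functor is bounded and satisfies the valuative criterion. He deduces that $\Pic^0_X$ is proper if the Picard functor is represented by a quasi-separated space. His theorem says nothing about the reduction of $\Pic^0_X$.
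\item Representability of the Picard functor was studied by Hartl and L\"utkebohmert \cite{HartlL} for strictly semistable models, and by Warner \cite{Warner} in characteristic zero. We use neither work.
\item Jiang \cite{Jiang} considers formal and analytic stacks of semistable sheaves over a discretely valued field. His properness statement concerns ideal sheaves of curves on a smooth space with a simple normal crossings model, in residue characteristic zero. He also states a form of our Proposition~\ref{family reduction}, after a quasi-\'etale covering of the base.
\end{enumerate}
\end{remark}

Theorem~\ref{picard} comes from the rank one case of the next theorem, which is the rigid analogue of the theorem of Gieseker, Maruyama, Simpson and Langer. Let $\fM$ be the stack, on rigid spaces over $K$, of flat families of semistable sheaves on $X$ with Hilbert polynomial $P$; see Definition~\ref{family}.

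\begin{thm}[Main Theorem]\label{main}
For every $K$, $\cX$, $H$ and $P$ the following hold.
\begin{enumerate}
\item $\fM$ is a quasi-compact rigid Artin stack: its diagonal is representable, and it admits a smooth surjection from a quasi-compact rigid space.
\item There is a morphism $\fM\to M$ to a rigid space through which every morphism from $\fM$ to a rigid space factors uniquely. The space $M$ is proper and has projective reduction.
\item For every complete algebraically closed extension $L$ of $K$, the set $M(L)$ is the set of S-equivalence classes of semistable sheaves on $X_L$ with Hilbert polynomial $P$.
\item The geometrically stable sheaves form the inverse image of a Zariski open subspace $M^s\subset M$, and this inverse image is a $\mathbb G_m$-gerbe over $M^s$.
\end{enumerate}
\end{thm}

For $P=1$ we have $M=X$, so ``projective reduction'' in (2) cannot be improved to ``projective''. Part (1) answers \cite[Question 6.2]{Li} in a corrected form. The groupoid proposed there contains only the isomorphisms which extend to the chosen formal models, so it misses multiplication by a scalar which is not a unit of the valuation ring.

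The difficulty is that $H$ need not extend to $\cX$, so the usual presentation by a Quot scheme is not available. The stack of sheaves does extend, but one has to lift invariant functions from its special fiber. In residue characteristic $p$ they lift through each infinitesimal thickening only after raising to a power, and there is no evident bound on these powers. We lift an abelian category of sheaves instead. It turns out to be a category of modules, and the characteristic polynomials of the operators on these modules supply the required functions.

Several ingredients have a history. Describing sheaves by finite dimensional modules follows \'Alvarez-C\'onsul and King \cite{AK}. Covering quiver moduli by universal localizations appears in \cite{AL}, building on \cite{Schofield}, and Toda \cite{Toda} gives analytic local descriptions of stacks of sheaves by quivers with relations. Our lifting argument is in the spirit of \cite{LV}, although the deformations here are not flat. The auxiliary space which we use is a noncommutative Hilbert scheme in the sense of \cite{Nori,VdB}.

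The paper is organized as follows. Section~\ref{prelim} states the algebraic results that we need. Section~\ref{reduction} reviews Hilbert polynomials and Li's semistable reduction theorem. In Section~\ref{modules} we construct the noncommutative algebras, and in Section~\ref{families} we use them to prove semistable reduction in families. In the last section we obtain $M$, locally, as the Stein factorization of an auxiliary space $Q$, and we prove both theorems.

\section{Notations}

The field $K$ is complete for a nontrivial absolute value. Its valuation ring, maximal ideal and residue field are $\cO$, $\fm$ and $k$, and $\pi$ denotes a nonzero element of $\fm$. The subscript $0$ means reduction modulo $\fm$. Rigid spaces are regarded as adic spaces, so their points need not be classical. ``Geometrically integral'' and ``geometrically normal'' refer to base change to the completed algebraic closure.

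If $R$ is a $\pi$-adically complete $\cO$-algebra, a \emph{flat sheaf over $R$} is a compatible system of finitely presented $R/\pi^\nu$-flat sheaves on the schemes $\cX\otimes R/\pi^\nu$. For admissible $R$ this is the same as an $R$-flat coherent sheaf on $\cX\times\Spf R$. A \emph{model} of a coherent sheaf is a coherent formal model without $\pi$-torsion. We use Raynaud's theory \cite{BL1}, the coherence of proper direct images \cite{Kiehl,Ullrich}, and the flattening theorem \cite[Theorem 4.1]{BL2}. The last says that a model of an $S$-flat sheaf on $X\times S$, with $S$ affinoid, becomes flat after an admissible blow-up of the model of $S$ and division by the $\pi$-torsion.

We fix $P$, of degree $d\geq0$ and with positive leading coefficient. Polynomials are ordered by their values at large integers. For a sheaf $G$ whose Hilbert polynomial $P_G$ has degree at most $d$, put
\[
\delta(G)=P_G-cP,
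\]
where the constant $c$ is chosen so that the result has degree less than $d$. This is additive in $G$. A sheaf $F$ whose Hilbert polynomial is a positive multiple of $P$ is \emph{semistable} if $\delta(F')\leq0$ for all $F'\subset F$. It is \emph{stable} if the inequality is strict for $0\ne F'\ne F$. This is Gieseker's condition, purity included. The semistable sheaves and $0$ form an abelian category of finite length. Two of them are \emph{S-equivalent} if they have the same Jordan--H\"older factors.

\section{Preliminaries on moduli spaces}\label{prelim}

\begin{thm}[\cite{Simpson}, {\cite[Theorem 4.1]{Langer}}]\label{langer}
The semistable sheaves on $\cX_0$ with Hilbert polynomial $P$ form an open substack $\fZ$, of finite type, of the stack of coherent sheaves. There are a projective $k$-scheme $Z$ and a closed morphism $q\colon\fZ\to Z$ with $q_*\cO_{\fZ}=\cO_Z$ whose geometric fibers are the S-equivalence classes.
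\end{thm}

Here $Z$ is a GIT quotient. No connectedness is needed, since one may carry out the construction on a projective space and pass to a closed invariant subscheme.

\begin{thm}[{\cite[\S5 and \S7]{AK}}]\label{kronecker}
Let $F_1,\dots,F_t$ be stable sheaves, with proportional Hilbert polynomials, on a projective scheme with a very ample $\cO(1)$ over an algebraically closed field. For $m\gg0$ and then $l\gg0$, the Kronecker modules
\[
H^0(F_i(m))\otimes H^0(\cO(l))\to H^0(F_i(m+l))
\]
are stable. That is, no nonzero proper submodule has a ratio of dimensions (source to target) as large as that of the module. Moreover some matrix $\theta$ with entries in $H^0(\cO(l))$ induces isomorphisms $H^0(F_i(m))^a\to H^0(F_i(m+l))^b$ for all $i$, with $a,b>0$.
\end{thm}

The last assertion is the detection of semistability by determinantal semi-invariants, applied to the direct sum of these modules.

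Next let $\GL_N$ act by conjugation on $V=\Mat_N^r$, and put $D=\mathbb Z[V]^{\GL_N}\otimes\cO$. A vector bundle of rank $N$ with $r$ endomorphisms $T_1,\dots,T_r$ on an $\cO$-scheme defines a map from that scheme to $\Spec D$, which we call its \emph{invariants}. We need the following facts.
\begin{enumerate}
\item[(I1)] $\mathbb Z[V]^{\GL_N}$ is finitely generated, and the algebra generated over it by the generic matrices is a finite module \cite{Seshadri}. Over any field, the invariants are generated by the image of $\mathbb Z[V]^{\GL_N}$ \cite{Donkin}.
\item[(I2)] Every invariant function on a closed invariant subscheme of $V_k$ has a power which comes from $D$. Disjoint closed invariant subsets have disjoint closed images in the quotient. These are consequences of geometric reductivity \cite{Seshadri}.
\item[(I3)] Over an algebraically closed field, the closed orbits are those of semisimple modules, and two modules have the same invariants if and only if they have isomorphic semisimplifications. The absolutely simple modules form the inverse image of an open subset of the quotient, over which they are a $\mathrm{PGL}_N$-torsor \cite{Artin,Procesi}.
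\end{enumerate}

\begin{lemm}[cf.~\cite{Nori,VdB}]\label{hilb}
Consider vector bundles $W$ of rank $N$ with endomorphisms $T_1,\dots,T_r$ and with $2N$ sections which generate $W$ under the $T_i$. Their isomorphism classes are represented by a scheme $\Hilb$, projective over $\Spec D$.
\end{lemm}

\begin{proof}
Let $E$ be the base change to $\cO$ of the finite algebra in (I1). It acts on $W$, so $W$ is a quotient of the pullback of $E^{2N}$. Thus $\Hilb$ is the subfunctor of the Grassmannian of rank $N$ quotients of $E^{2N}$ over $\Spec D$ on which the kernel is stable under the $T_i$ and the quotient has the prescribed invariants. Both conditions are closed.
\end{proof}

\section{Semistable reduction of coherent sheaves}\label{reduction}

The first two results of this section are due to Li \cite[Theorems 4.2 and 5.8, Proposition 4.5]{Li}. Since smoothness is a standing assumption in his paper, we include proofs. Both results apply over any complete extension of $K$.

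\begin{lemm}\label{hilbert}
For a coherent sheaf $F$ on $X$, the Hilbert polynomial $P_F$ of the reduction of a model is independent of the model. It is additive, invariant under field extension and locally constant in flat families. Its degree is the dimension of the support of $F$.
\end{lemm}

\begin{proof}
After scaling, two models satisfy $a\cF\subset\cF'\subset\cF$ with $0\ne a\in\fm$. Over $R=\cO\langle s,t\rangle/(st-a)$, the sheaf $\cF'_R+s\cF_R$ is a model of the constant family on an annulus. It equals $\cF_R$ where $s$ is invertible and $\cF'_R$ where $t$ is invertible. Flatten it. The blown-up base has connected special fiber, so $\cF_0$ and $\cF'_0$ have the same Hilbert polynomial.

Flattening also gives local constancy, and invariance under field extension is clear. For $F'\subset F$, the sheaf $F'\cap\cF$ is a model of $F'$ with flat quotient, which gives additivity. Finally the support of $\cF$ is $\cO$-flat, so its two fibers have the same dimension.
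\end{proof}

\begin{thm}[Langton \cite{Langton}, Li]\label{langton}
A sheaf $F$ on $X$ with $P_F=P$ is semistable if and only if it has a model with semistable reduction. In particular semistability is preserved by field extension.
\end{thm}

\begin{proof}
The ``if'' part follows by intersecting subsheaves with the model. Let $F$ be semistable. Write $\delta_e$ for $\delta$ with the terms of degree less than $e$ removed. Call a model $\cF$ \emph{$e$-good} if $\delta_e\leq0$ on all subsheaves of $\cF_0$. Every model is $d$-good, and we want a $0$-good one.

Suppose that $\cF$ is $(e+1)$-good but not $e$-good. By the Harder--Narasimhan filtration, $\delta_e$ has a maximum $ct^e>0$ on subsheaves of $\cF_0$. The number $c$ lies in a fixed discrete subgroup of $\mathbb Q$. Let $B$ be the largest subsheaf attaining the maximum, and put $G=\cF_0/B$. Then $\delta_e\geq0$ on quotients of $B$, and $\delta_e<0$ on nonzero subsheaves of $G$. Hence $\Hom(B,G)=0$ and $G$ is pure of dimension $d$.

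The Quot spaces of the sheaves $\cF/\pi^\nu$ are locally of finite presentation \cite[Tag 09TQ]{Stacks}. They are schemes, being thickenings of a scheme, and they form a formal scheme. Its special fiber has zero tangent space at $G$, so the component through $G$ is $\Spf\cO/a$ for some $a\in\fm$. We have $a\ne0$ because $F$ is semistable. Let $\cG$ be the universal quotient over $\cO/a$, and let $\cF^1=\ker(\cF\to\cG)$. The chain $a\cF^1\subset a\cF\subset\cF^1$ gives an exact sequence of $\cO/a$-flat sheaves with reduction
\begin{equation}\label{flip}
0\to G\to\cF^1_0\to B\to0.
\end{equation}
This sequence does not split. Otherwise a retraction would lift to a retraction $\cF^1/b\to\cG/b$ for some $b\in\fm$ dividing $a$. Let $\cF^2$ be the kernel of $\cF^1\to\cG/b$, and put $\cG'=\cF/\cF^2$. Then $\cG'$ is killed by $ab$, we have $\cG'/a=\cG$, and multiplication by $a$ identifies $\cG/b$ with $a\cG'$. So $\cG'$ is flat over $\cO/ab$, contrary to the definition of $a$.

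By \eqref{flip}, every $B'\subset\cF^1_0$ satisfies $\delta_e(B')\leq ct^e$, with equality only if $B'\cap G=0$. In particular $\cF^1$ is $(e+1)$-good. Repeat the construction, obtaining pairs $B_i,G_i$. If no $e$-good model appears, then $c$ is eventually constant. From then on there are injections $B_{i+1}\to B_i$ and $G_i\to G_{i+1}$ with the same cokernel, on which $\delta_e=0$. Eventually the coefficient of $t^d$ in $P_{B_i}$ is constant too, and then the cokernel has dimension less than $e\leq d-1$. So the $G_i$ increase inside a common reflexive hull \cite[\S1.1]{HuybrechtsLehn}, and they stabilize. Then $B_{i+1}\to B_i$ is an isomorphism, which splits \eqref{flip}. This is a contradiction.
\end{proof}

\begin{defi}\label{family}
A \emph{family} over a rigid space $S$ is an $S$-flat coherent sheaf on $X\times S$ whose fibers at classical points are semistable with Hilbert polynomial $P$. Families form the stack $\fM$. A \emph{formal family} is a flat sheaf over an admissible $\cO$-algebra $R$ whose reduction is a point of $\fZ(R_0)$. It \emph{lies over} an open set $U\subset Z$ if $\Spec R_0$ maps into $U$.
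\end{defi}

\begin{lemm}\label{all points}
The fibers of a family are semistable at all points of the base.
\end{lemm}

\begin{proof}
Locally choose a flat model. A destabilizing quotient over a complete field $L$ gives an $\cO_L$-point of the formal Quot scheme of this model, with some Hilbert polynomial. That formal scheme is locally topologically of finite type over $\cO$, and its generic fiber is now nonempty. So it has a point over the valuation ring of a finite extension of $K$. This destabilizes a classical fiber after a field extension, contrary to Theorem~\ref{langton}.
\end{proof}

\section{Sheaves as modules}\label{modules}

\subsection{The special fiber}

Let $B$ be a commutative ring and $W$ a graded $B[x_0,\dots,x_n]$-module. Write $H^i_p(W)_j$ for the $p$-th homology of the degree $j$ part of the Koszul complex on $x_0,\dots,x_i$. Its terms are $\bigwedge^pB^{i+1}\otimes W_{j-p}$. Consider the condition
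\[
(\mathrm K_j)\qquad H^i_p(W)_j=0\ \text{ for all }p>0\text{ and }0\leq i\leq n,\qquad H^n_0(W)_j=0.
\]
The following lemma is a form of Cartan's test for involutivity; compare \cite{GS,BayerStillman}.

\begin{lemm}\label{koszul}
Let $l>n$. Consider the quasi-coherent sheaves $F$ on $\mathbb P^n_B$ such that
\begin{enumerate}
\item[(a)] each $x_i$ is a nonzerodivisor on $F/(x_0,\dots,x_{i-1})F$;
\item[(b)] $H^p(F(j))=0$ for all $p>0$ and $j\geq0$.
\end{enumerate}
The functor $F\mapsto\bigoplus_{j=0}^lH^0(F(j))$ is an equivalence from these sheaves to the graded modules $W$ concentrated in degrees $0,\dots,l$ which satisfy $(\mathrm K_j)$ for $n<j\leq l$. Its inverse $\Psi$ preserves short exact sequences and direct sums, and $H^0(\Psi(W)(j))$ commutes with products in $W$ for $j\geq0$. If $W$ is finitely presented over $B$, then $\Psi(W)$ is finitely presented.
\end{lemm}

\begin{proof}
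Extend $W$ by defining successively, for $j\geq l$,
\[
W_{j+1}=\coker\Bigl(\textstyle\bigwedge^2B^{n+1}\otimes W_{j-1}\to B^{n+1}\otimes W_j\Bigr).
\]
This is the only extension with $H^n_0=H^n_1=0$ in degree $j+1$. We claim that $(\mathrm K_j)$ implies $(\mathrm K_{j+1})$. There are exact sequences
\[
(H^{i-1}_p)_j\to(H^{i-1}_p)_{j+1}\to(H^i_p)_{j+1}\to(H^{i-1}_{p-1})_j,
\]
where $H^{-1}_p=0$ for $p>0$. For $p\geq2$ the outer terms vanish, so $(H^i_p)_{j+1}=0$ by induction on $i$. For $p=1$ the first term vanishes, so every $(H^i_1)_{j+1}$ injects into $(H^n_1)_{j+1}=0$. This proves the claim.

Let $\overline W$ be the resulting module and $\Psi(W)$ its sheaf. Sheafifying the Koszul complexes gives (a). Put $A=B[x_0,\dots,x_n]$. For $j\geq0$ we have
\[
\Ext^p_A(B,\overline W)_j=H^n_{n+1-p}(\overline W)_{j+n+1}=0.
\]
The module $A/(x_0^t,\dots,x_n^t)$ is an iterated extension of modules $B(-a)$ with $a\geq0$. So all local cohomology of $\overline W$ at the irrelevant ideal vanishes in degrees $j\geq0$. This gives (b) and $H^0(\Psi(W)(j))=\overline W_j$.

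Conversely let $F$ satisfy (a) and (b). For $j>n$ the Koszul complexes of sheaves ending in $F(j)$ are finite resolutions by acyclic sheaves, and the one with $i=n$ resolves zero. Hence $\bigoplus_{j\geq0}H^0(F(j))$ satisfies $(\mathrm K_j)$, and it is the extension of its truncation. This proves the equivalence.

By $(\mathrm K_{j+1})$, the module $W_{j+1}$ has a functorial resolution by finite sums of the earlier $W_i$. So it is exact in $W$, and it commutes with sums and products. Finally $\overline W$ is generated by $W$, with the multiplication table of $W$ as relations.
\end{proof}

Given $\pi$, put $\cX_\nu=\cX\otimes\cO/\pi^\nu$ for $\nu\geq1$. If $R$ is a commutative $\cO/\pi^\nu$-algebra, we regard a quasi-coherent sheaf on $\cX_\nu\otimes R$ as one on $\cX_\nu$ with an action of $R$.

\begin{prop}\label{level one}
Let $\Sigma$ be a finite set of stable sheaves on $\cX_0\otimes\bar k$ whose Hilbert polynomials are multiples of $P$. There are an element $\pi$, a finitely generated associative $\cO/\pi$-algebra $\Lambda_1$, a full subcategory $\bA_1$ of the quasi-coherent sheaves on $\cX_1$, and an $\cO$-linear equivalence $\Phi$ from $\bA_1$ to $\Lambda_1$-modules, with the following properties.
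\begin{enumerate}
\item $\bA_1$ is closed under kernels, cokernels, direct sums and extensions on $\cX_1$.
\item Each $F\in\Sigma$ lies in $\bA_1$, and $\Phi(F)$ is simple over $\Lambda_1\otimes\bar k$. There is a number $N$ such that every coherent sheaf over a field which lies in $\bA_1$ has Hilbert polynomial $cP$ and a module of dimension $cN$, for some $c$.
\item For $G\in D^-_{\mathrm{qc}}(\cX_1)$, the functor $W\mapsto\Ext^1(G,\Phi^{-1}W)$ commutes with products.
\item Let $\cF$ be an $R$-flat sheaf on $\cX_1\otimes R$. If $\cF\in\bA_1$, then $\cF$ is finitely presented if and only if $\Phi(\cF)$ is finite projective over $R$. If $\cF$ is finitely presented, then the set of points of $\Spec R$ at which its fiber lies in $\bA_1$ is open, and $\cF\in\bA_1$ if this set is everything.
\end{enumerate}
\end{prop}

\begin{proof}
Enlarge $\Sigma$ so that it is stable under $\mathrm{Aut}(\bar k/k)$. By avoiding associated points, choose sections $x_0,\dots,x_d$ of powers of $H$ which form a regular sequence on each $F\in\Sigma$. The final quotients are zero. Raise the $x_i$ to powers so that they are sections of one very ample $H^c$, and add further sections to get a closed immersion $\cX_0\to\mathbb P^n_k$. Then (a) holds on $\Sigma$. By finite presentation the immersion extends to a closed immersion $\cX_1\to\mathbb P^n_{\cO/\pi}$ for some $\pi$. Let $I$ be a finitely generated homogeneous ideal defining it.

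Choose $m$ and $l$ as in Theorem~\ref{kronecker}. We take them so large that each $F\in\Sigma$ is $m$-regular, that all sections of $\cO(l)$ on $\cX_0$ are polynomials in the $x_i$, and that $l-n$ is positive and exceeds the degrees of the generators of $I$. Put
\[
\Phi(F)=\bigoplus_{j=0}^lH^0(F(m+j)),\qquad N_j=P(c(m+j)),\qquad N=\sum_{j=0}^l N_j.
\]
Graded $(\cO/\pi)[x_0,\dots,x_n]/I$-modules concentrated in degrees $0,\dots,l$ are the modules over a finite $\cO/\pi$-algebra $\Pi$.

We use two operations. First, given a matrix over such an algebra which defines a map between finite sums of the $W_j$, we may adjoin the entries of an inverse. The new algebra is finitely generated, and its modules are the old modules on which the matrix is bijective. Second, suppose that a matrix with coefficients in a finite extension $k'$ of $k$ is bijective on all $\Phi(F)$, $F\in\Sigma$. The regular representation of $k'$ turns it into a larger matrix over $k$. Over $\bar k$ that matrix can be made block triangular, with conjugates of the original on the diagonal, so it is still bijective on all $\Phi(F)$. We may then lift it to $\cO/\pi$. We call this \emph{descending} the matrix.

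Descend the matrix $\theta$ of Theorem~\ref{kronecker} and invert it, obtaining an algebra $\Pi'$. For $F\in\Sigma$, the module $\Phi(F)$ is simple over $\Pi'\otimes\bar k$. Indeed, $\theta$ is bijective on any submodule $W$, so by stability $(W_0,W_l)$ is zero or everything. In the first case $W=0$, since $x_0$ is injective. In the second $W=\Phi(F)$, by regularity. The density theorem now shows that $\Pi'\otimes\bar k$ surjects onto the product of the algebras $\End_{\bar k}\Phi(F)$, taken over the distinct isomorphism classes of these modules.

We can therefore find the following matrices over $\Pi'\otimes\bar k$.
\begin{itemize}
\item For $0\leq j\leq l$, a map $\alpha_j\colon W_0^{N_j}\to W_j^{N_0}$ which is bijective on every $\Phi(F)$.
\item For each of the Koszul complexes $(C_\bullet,\partial)$ in $(\mathrm K_j)$, $n<j\leq l$, a map $h\colon C_p\to C_{p+1}$ for which $u=\partial h+h\partial$ is the identity on every $\Phi(F)$, in those homological degrees where $(\mathrm K_j)$ requires exactness.
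\end{itemize}
Descend the $\alpha_j$ and the $h$. This replaces each complex by a sum of copies of itself, and we define $u$ by the same formula. Let $\Lambda_1$ be obtained from $\Pi'$ by inverting the $\alpha_j$, and the $u$ in the degrees just specified. Every $\Lambda_1$-module satisfies $(\mathrm K_j)$ for $n<j\leq l$. Indeed $u$ commutes with $\partial$, so a cycle $z$ in such a degree equals $\partial u^{-1}hz$.

Let $\bA_1$ consist of the sheaves $F$ on $\cX_1$ such that $F(m)$ satisfies (a) and (b), and such that $\theta$, and then the $\alpha_j$ and the $u$, are bijective on $\Phi(F)$. For a $\Lambda_1$-module $W$, the module $\overline W$ is generated in degrees at most $n$, so it is killed by $I$. Hence Lemma~\ref{koszul} shows that $\Phi$ is an equivalence from $\bA_1$ to $\Lambda_1$-modules, whose inverse is exact and preserves sums. Each defining condition of $\bA_1$ is preserved by extensions. This proves (1).

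The first assertion of (2) holds by construction. For the second, the $\alpha_j$ show that $h^0(F(m+j))/N_j$ is independent of $j\in\{0,\dots,l\}$, and $l$ exceeds the degrees of both polynomials.

For (3), represent $G$ by a bounded above complex of direct sums of sheaves $\cO(-j)$ with $j\geq m$. By (b), $\mathrm{RHom}(G,\Phi^{-1}W)$ is computed by a complex whose terms are products of groups $H^0(\Phi^{-1}W(j))$. These commute with products in $W$.

The first assertion of (4) follows from cohomology and base change in one direction, and from Lemma~\ref{koszul} over $R$ in the other. For the second, condition (a) on fibers is open and implies (a) for $\cF$, by \cite[IV, 11.3.8]{EGA} and properness. By Serre vanishing only finitely many $j$ matter in (b), so cohomology and base change applies. The remaining conditions say that certain maps of vector bundles on $\Spec R$ are isomorphisms.
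\end{proof}

\subsection{Lifting to the valuation ring}

Let $\bA_\nu$ be the category of quasi-coherent sheaves on $\cX_\nu$ which have a finite filtration with quotients in $\bA_1$. The next proposition is the key step of the paper. It uses no line bundle on $\cX_\nu$.

\begin{prop}\label{lift}
Each $\bA_\nu$ is closed under kernels, cokernels and direct sums. There are a $\pi$-adically complete $\cO$-algebra $\Lambda$ with $\Lambda/\pi=\Lambda_1$ and compatible $\cO$-linear equivalences, extending $\Phi$, from $\bA_\nu$ to $\Lambda/\pi^\nu$-modules.
\end{prop}

\begin{proof}
An object of $\bA_\nu$ killed by $\pi$ lies in $\bA_1$, by Proposition~\ref{level one}(1). Let $f\colon F\to G$ be a map in $\bA_\nu$. Suppose first that $G\in\bA_1$, and argue by induction on the length of a filtration of $F$. Let $F'\subset F$ be its last proper step. Then $G'=\coker(F'\to G)$ lies in $\bA_1$, so $g\colon F/F'\to G'$ is a map in $\bA_1$. Now $\coker f=\coker g$, and $\ker f$ is an extension of $\ker g$ by $\ker(F'\to G)$. The general case follows by the dual induction on $G$. It follows that $F\in\bA_\nu$ if and only if all $\pi^iF/\pi^{i+1}F$ lie in $\bA_1$. So $\bA_\nu$ is closed under sums.

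We construct projective objects $\cP_\nu\in\bA_\nu$ with $\cP_{\nu+1}/\pi^\nu=\cP_\nu$, starting from $\cP_1=\Phi^{-1}(\Lambda_1)$. Given $\cP_\nu$, consider the functor
\[
G\longmapsto\Ext^1_{\cX_{\nu+1}}(\cP_\nu,G)
\]
on $\bA_1$. It is left exact, because $\Hom(\cP_\nu,-)$ is exact on $\bA_1$. It commutes with products by Proposition~\ref{level one}(3), applied to the derived pullback of $\cP_\nu$ from $\cX_{\nu+1}$ to $\cX_1$. A functor on a module category which preserves limits is representable (Watts' theorem). So there is a universal extension
\[
0\to\mathcal J\to\cP_{\nu+1}\to\cP_\nu\to0
\]
on $\cX_{\nu+1}$, with $\mathcal J\in\bA_1$. For $G\in\bA_1$ the connecting map $\Hom(\mathcal J,G)\to\Ext^1(\cP_\nu,G)$ is bijective, so $\Hom(\cP_{\nu+1},G)=\Hom(\cP_\nu,G)$. Hence $\cP_{\nu+1}/\pi=\cP_1$. The surjection $\cP_{\nu+1}/\pi^\nu\to\cP_\nu$ splits and is an isomorphism modulo $\pi$, so it is an isomorphism.

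Let $Y\to\cP_{\nu+1}$ be a surjection in $\bA_{\nu+1}$. The induced map $Y/\pi^\nu Y\to\cP_\nu$ has a section. The inverse image $Y'\subset Y$ of this section is an extension of $\cP_\nu$ by $\pi^\nu Y\in\bA_1$. Universality gives a map $\cP_{\nu+1}\to Y'$ over $\cP_\nu$. The composite $\cP_{\nu+1}\to Y\to\cP_{\nu+1}$ is the identity on $\cP_\nu$, hence by universality also on $\mathcal J$. So it is an automorphism, and $Y\to\cP_{\nu+1}$ splits. Thus $\cP_{\nu+1}$ is projective.

The exact functor $\Hom(\cP_\nu,-)$ restricts to $\Phi$ on $\bA_1$. Filtering by powers of $\pi$, we see that it is faithful and commutes with sums. So $\cP_\nu$ is a small projective generator, and $\bA_\nu$ is equivalent to the category of modules over $\Lambda_\nu=\End(\cP_\nu)^{\mathrm{op}}$. By projectivity $\Lambda_{\nu+1}/\pi^\nu=\Lambda_\nu$. Take $\Lambda=\varprojlim\Lambda_\nu$.
\end{proof}

\begin{prop}\label{flat sheaves}
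Let $R$ be a $\pi$-adically complete commutative $\cO$-algebra. Then $\Phi$ induces an equivalence, compatible with base change, between flat sheaves over $R$ whose fibers over $\Spec R/\pi$ lie in $\bA_1$, and $\Lambda\otimes R$-modules which are finite projective over $R$.
\end{prop}

\begin{proof}
We may assume that $\pi^\nu R=0$. Objects of $\bA_\nu$ with an $R$-action correspond to $\Lambda\otimes R$-modules. Tensoring with an $R$-module is a cokernel of direct sums, so it preserves $\bA_\nu$ and commutes with $\Phi$. Hence $\Phi$ respects base change and flatness. An $R$-flat sheaf $\cF$ with $\cF/\pi\in\bA_1$ lies in $\bA_\nu$, since
\[
\pi^i\cF/\pi^{i+1}\cF=(\cF/\pi)\otimes_R(\pi^iR/\pi^{i+1}R).
\]
For flat objects, finite presentation can be checked modulo $\pi$. Now apply Proposition~\ref{level one}(4).
\end{proof}

\subsection{Charts}

Lift generators of $\Lambda_1$ to $T_1,\dots,T_r\in\Lambda$. This presents $\Lambda$ as a quotient of the $\pi$-adic completion of a free algebra. We call the elements of the kernel the \emph{relations}. With these $r$ and $N$ we use the notation $V$, $D$, $\Hilb$ of Section~\ref{prelim}. Let $\Rep\subset V_k$ be the closed subscheme of $\Lambda\otimes k$-modules. By Propositions~\ref{level one} and~\ref{flat sheaves}, $[\Rep/\GL_N]$ is an open substack of the stack of coherent sheaves on $\cX_0$. Fix an ample line bundle $\mathcal L$ on $Z$.

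\begin{defi}
A \emph{chart} is an open set $U=\{s\ne0\}\subset Z$, where $s$ is a section of a positive power of $\mathcal L$, together with data $\Lambda,\Phi,T_i,N$ as above and an element $f\in D$ such that
\[
q^{-1}(U)=[\Rep_f/\GL_N].
\]
\end{defi}

For a chart, invariants descend to a homomorphism $D[1/f]\to\Gamma(U,\cO_U)$. By (I2), every function on $U$ has a power in its image.

\begin{prop}\label{charts}
Every finite subset of $Z$ is contained in a chart.
\end{prop}

\begin{proof}
We may assume that the points are closed. Let $\Sigma$ consist of the stable summands of the corresponding polystable sheaves over $\bar k$, and carry out the construction above. Since $\bA_1$ is closed under extensions, $[\Rep/\GL_N]$ contains the fibers of $q$ over our points. Since $q$ is closed, it contains $q^{-1}(U')$ for some open neighborhood $U'$ of them. We may assume that $\mathcal L$ is trivial on $U'$.

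Let $\Rep'\subset\Rep$ be the open set corresponding to $q^{-1}(U')$. The polystable sheaves give semisimple modules, hence closed orbits contained in $\Rep'$. By (I2) some invariant $f_0$ on $\Rep$ vanishes outside $\Rep'$ and is nonzero on these orbits. It descends to $U'$, and $[\Rep_{f_0}/\GL_N]=q^{-1}(U'_{f_0})$. Choose $s$ such that $U=\{s\ne0\}$ contains our points and lies in $U'_{f_0}$. As a function on $\Rep_{f_0}$, the section $s$ has the form $f_1/f_0^a$ with $f_1$ invariant. Let $f\in D$ lift a power of $f_0f_1$.
\end{proof}

\section{Semistable reduction in families}\label{families}

\begin{prop}\label{family reduction}
Every family is, locally on the base, the generic fiber of a formal family.
\end{prop}

\begin{proof}
Let $F$ be a family over $S$, and let $s\in S$ have completed residue pair $(L,L^+)$. We first find a model of $F_s$ over $L^+$.

By Lemma~\ref{all points} and Theorem~\ref{langton}, $F_s$ has a model $\cF$ over $\cO_L$ with semistable reduction. Since $Z$ is proper, the resulting point of $Z$ extends to the valuation ring $L^+/\fm_L$. Choose a chart $U$ containing the image of its spectrum. The invariants $D[1/f]\to\cO_L$ of $W=\Phi(\cF)$ take values in $L^+$, because their reductions factor through $\Gamma(U,\cO_U)$. A basis of $W$, followed by $N$ zeros, gives an $L$-point of $\Hilb$. By Lemma~\ref{hilb} it extends to an $L^+$-point. This is a free $L^+$-lattice $W^+\subset W[1/\pi]$ stable under the $T_i$, hence under $\Lambda$. By Proposition~\ref{flat sheaves} it defines a flat sheaf $\cF^+$ over $L^+$ with generic fiber $F_s$. Its closed fiber is semistable, since $f$ is a unit in $L^+$.

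Now we spread out $\cF^+$. After shrinking $S$, choose any flat model $\cG$ of $F$ over an admissible $R$ which maps to $L^+$. Let $\cG^+$ be its pullback to $L^+$. After scaling we have $\pi^\nu\cG^+\subset\cF^+\subset\cG^+$, and $\cG^+/\cF^+$ is finitely presented over $L^+/\pi^\nu$. This ring is the filtered colimit of the rings $R'/\pi^\nu$, where $\Spf R'$ runs over affine neighborhoods of the specialization of $s$ in admissible blow-ups of $\Spf R$. After replacing $R$, the quotient $\cG^+\to\cG^+/\cF^+$ therefore descends to a finitely presented quotient $\cG\to\mathcal C$ killed by $\pi^\nu$. Its kernel $\cF'$ is a model of $F$.

Flatten $\cF'$ and replace $R$ again. We get a flat sheaf $\cF''$ and maps $\cF''\to\cG\to\cF''$ whose composites in both orders are $\pi^\nu$. The first map has cokernel $\mathcal C$. Its pullback to $L^+$ is injective, by flatness, and has image $\cF^+$. So the fiber of $\cF''$ at the specialization of $s$ is semistable. Since $\fZ$ is open, $\cF''$ is a formal family near that point.
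\end{proof}

\begin{prop}\label{specialization}
A family over $S$ determines a continuous map $|S|\to|Z|$, computed by any local formal model which is a formal family. For a chart $U$, let $\fM_U\subset\fM$ be the open substack on which this map lands in $U$. Then $\Phi$ induces a fully faithful functor from $\fM_U$ to vector bundles of rank $N$ with an action of $\Lambda$.
\end{prop}

\begin{proof}
Homomorphisms between the generic fibers of two flat sheaves over an admissible $R$ are obtained from homomorphisms of the models by inverting $\pi$. The same holds for modules. So Proposition~\ref{flat sheaves} remains fully faithful after inverting $\pi$.

Suppose that two formal families over $R$ have isomorphic generic fibers. Near any point of $\Spec R_0$ they lie over a common chart, by Proposition~\ref{charts}. Their modules become isomorphic after inverting $\pi$, so they have the same invariants $D\to R$. By (I3) their geometric fibers over $\Spec R_0$ have the same composition factors as modules. By Proposition~\ref{level one}(2) these factors are sheaves with $\delta=0$, so the fibers are S-equivalent. Thus the map to $Z$ is independent of the model. By Proposition~\ref{family reduction} and full faithfulness, the locally defined maps and modules glue.
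\end{proof}

The same argument applies over $\cO_L$, for any complete extension $L$ of $K$. So a semistable sheaf $F$ on $X_L$ with Hilbert polynomial $P$ has a well defined \emph{specialization} in $Z$. If it lies in a chart, $F$ has a well defined $\Lambda\otimes L$-module $\Phi(F)$.

\begin{lemm}\label{JH}
S-equivalent sheaves on $X_L$ have the same specialization. If $F$ specializes into a chart, then the subsheaves $F'\subset F$ with $\delta(F')=0$ correspond to the submodules of $\Phi(F)$. Two such sheaves are S-equivalent if and only if their modules have isomorphic semisimplifications.
\end{lemm}

\begin{proof}
Let $\cF$ be a model with semistable reduction, let $\delta(F')=0$, and put $\cF'=F'\cap\cF$. Then $\cF'\oplus\cF/\cF'$ is a model of $F'\oplus F/F'$ whose reduction is S-equivalent to $\cF_0$. This proves the first assertion. If $F$ specializes into a chart, this reduction lies in $\bA_1$, and so do its two summands. So $F'$ gives a submodule. Conversely a submodule gives a saturated sublattice of $\Phi(\cF)$, hence a subsheaf, and it has $\delta=0$ by Proposition~\ref{level one}(2). The last assertion follows from Proposition~\ref{flat sheaves}, which is fully faithful in all ranks.
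\end{proof}

\section{Proof of the Main Theorem}

\subsection{The auxiliary space $Q$}

Fix a chart $U$, and let $C$ be the $\pi$-adic completion of $D[1/f]$. Let $\mathcal H$ be the $\pi$-adic completion of $\Hilb\times_D\Spec D[1/f]$. It is projective over $\Spf C$, so $\mathcal H^{\rig}$ is the part of $\Hilb^{\mathrm{an}}$ over $\Sp C[1/\pi]$. The completed free algebra acts on the universal bundle of $\mathcal H$. Let $Q\subset\mathcal H^{\rig}$ be the closed subspace on which the relations act by zero, and let $\cQ\subset\mathcal H$ be its schematic closure. Then $\cQ$ is an admissible formal scheme, projective over $\Spf C$.

By Proposition~\ref{flat sheaves}, $\cQ$ represents formal families $\cF$ over $U$ together with $2N$ generators of the $\Lambda$-module $\Phi(\cF)$. By Proposition~\ref{specialization}, $Q$ likewise represents objects $F$ of $\fM_U$ with $2N$ generators of $\Phi(F)$. To see this, note that such a pair gives a map to $\Hilb^{\mathrm{an}}$ over $\Sp C[1/\pi]$. The map lands in $Q$, because the action of the completed free algebra is determined by the $T_i$. The pullback of the universal family has the module $\Phi(F)$, so it is $F$.

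For an open set $U'\subset Z$, let $\cB(U')$ be the ring of \emph{functions on formal families over $U'$}. These are the rules which assign to each such family over $R$ an element of $R$, compatibly with isomorphisms and base change.

\begin{lemm}\label{functions}
For $g\in D[1/f]$, evaluation on the universal family identifies $\cB(U_g)$ with $\Gamma(\cQ_g,\cO_{\cQ})$. It also identifies the functions on $\fM_U$ with $\Gamma(Q,\cO_Q)$, compatibly with passage to the generic fiber.
\end{lemm}

\begin{proof}
The argument is the same in the formal and rigid cases. Injectivity holds because every family locally has generators. Let $h$ be a function on the auxiliary space. Let $W$ be the module of a family over a base $S$, with bases $\epsilon,\epsilon'$, and let $w$ be any $N$-tuple of sections. If $a,b$ are homogeneous coordinates on $\mathbb P^1$, then $(a\epsilon,\,aw+b\epsilon')$ generates $W\boxtimes\cO(1)$ on $S\times\mathbb P^1$. Functions on $S\times\mathbb P^1$ come from $S$, so
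\[
h(W,(\epsilon,w))=h(W,(0,\epsilon')).
\]
The common value is thus independent of all choices, and these values glue to a function $h(W)$.

It remains to show that $h(W,(w',w))=h(W)$ for an arbitrary generating tuple $(w',w)$. Consider $(w'+\tau\epsilon',w)$ over the formal affine line, respectively the unit disc, with coordinate $\tau$. It generates on an open set containing $\tau=0$. The required equality holds where $\det(w'+\tau\epsilon')$ is invertible. This determinant is a monic polynomial in $\tau$, so its nonvanishing locus is schematically dense. Hence the equality holds at $\tau=0$.
\end{proof}

By the direct image theorem, $\cB(U)=\Gamma(\cQ,\cO_{\cQ})$ is a finite $C$-algebra and $\cB(U_g)=\cB(U)\langle1/g\rangle$. These algebras are $\cO$-flat, so they are admissible. Since $\cQ$ is flat and quasi-compact, a function vanishing on $\cQ_0$ is divisible by an element of $\fm$. Thus
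\begin{equation}\label{inject}
\cB(U_g)\otimes k\longrightarrow\Gamma(\cQ_{g,0},\cO)\quad\text{is injective.}
\end{equation}
In particular the proper map $\cQ_0\to\Spec\cB(U)_0$ is surjective. On generic fibers, $\rho\colon Q\to\Sp\cB(U)[1/\pi]$ is the Stein factorization of $Q\to\Sp C[1/\pi]$. So $\rho$ is proper and surjective, and $\rho_*\cO_Q$ is the structure sheaf.

\subsection{The formal model}

Cover $Z$ by finitely many charts $U_i=\{s_i\ne0\}$, and index the objects above by $i$. Replacing the $s_i$ by powers, we may assume that they are sections of the same power of $\mathcal L$, and that $s_j/s_i$ is the image of some $g_{ij}\in D_i[1/f_i]$. We take $g_{ii}=1$. Then
\[
\cB(U_i)\langle1/g_{ij}\rangle=\cB(U_i\cap U_j)=\cB(U_j)\langle1/g_{ji}\rangle,
\]
and similarly for triple intersections. So the $\cM_i=\Spf\cB(U_i)$ glue to an admissible formal scheme $\cM$. Every formal family over $R$ defines a morphism $\Spf R\to\cM$, under which the inverse image of $\cM_i$ is the locus lying over $U_i$.

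\begin{prop}\label{projective}
The special fiber $\cM_0$ is projective over $k$.
\end{prop}

\begin{proof}
On the special fiber of any formal family, $g_{ij}$ is the pullback of $s_j/s_i$. By \eqref{inject}, we have $g_{il}=g_{ij}g_{jl}$ in $\cB(U_i\cap U_j)\otimes k$. So the $g_{ij}$ define a line bundle on $\cM_0$, and for each $l$ the functions $(g_{il})_i$ define a section of it. The nonvanishing locus of this section is the affine scheme $\cM_{l,0}$. Hence the line bundle is ample, and $\cM_0$ is quasi-projective.

Let $\Gamma\subset Z\times\cM_0$ be the union of the images of the special fibers of all formal families. Its part over $U_i$ is the image of $\cQ_{i,0}$. This scheme is proper over $\Spec C_{i,0}$, hence over $U_i$. Since $\cM_0$ is separated, $\Gamma$ is closed, and with its reduced structure it is proper over $Z$. So $\Gamma$ is proper over $k$. It surjects onto $\cM_0$, which is therefore proper.
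\end{proof}

\subsection{Proof of the Main Theorem}

Put $M=\cM^{\rig}$ and $M_i=\cM_i^{\rig}$. By Proposition~\ref{projective} and \cite{Temkin}, $M$ is proper with projective reduction. By Proposition~\ref{family reduction} a family locally defines a map to $M$. By Lemma~\ref{functions} this map does not depend on the formal model. We obtain a morphism $\fM\to M$ under which the inverse image of $M_i$ is $\fM_{U_i}$.

We shall use the following degeneration. Let $y$ be a point of $Q_i$ with values in an algebraically closed pair $(L,L^+)$, and let $W$ be its module over $L$. The Rees construction for a composition series gives a free $L[\tau]$-module with operators $T_j$. It is isomorphic to $W$ over $\tau\ne0$, and its fiber at $\tau=0$ is the semisimplification of $W$. Its invariants are constant. Taking a basis, followed by zeros, as generators, we get a map from the affine line over $\Spa(L,L^+)$ to $\mathcal H_i^{\rig}$. The relations vanish for $\tau\neq0$, hence everywhere, so this is a map
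\begin{equation}\label{rees}
\mathbb A^1_{(L,L^+)}\longrightarrow Q_i.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Two families over $S$ lie, locally on $S$, over a common chart. By Proposition~\ref{specialization}, the isomorphisms between them form a closed subspace of the space of isomorphisms between two vector bundles. So the diagonal is representable. For a family over $S$, the fiber product $Q_i\times_{\fM}S$ is the open set of generating tuples in the vector bundle $W^{2N}$ over the open subspace of $S$ lying over $U_i$. It is smooth and surjective over that subspace. So $\coprod Q_i\to\fM$ is a smooth surjection.

(2) Let $\fM\to Y$ be a morphism to a rigid space, and let $\varphi\colon Q_i\to Y$ be the induced map. Two maps to $Q_i$ with isomorphic modules have the same composite with $\varphi$, because together they factor through $Q_i\times_{\fM}Q_i$. Hence the composite of \eqref{rees} with $\varphi$ is constant for $\tau\ne0$, with value $\varphi(y)$. It has the same value at $\tau=0$, since a small disc around the origin maps into an affinoid. So $\varphi(y)$ depends only on the semisimplification of $W$.

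Two points of $Q_i$ with the same image in $M_i$ can be represented over a common pair $(L,L^+)$ with the same map to $M_i$. Their modules then have the same invariants, hence the same semisimplification. So $\varphi$ is constant on the fibers of $\rho_i$. Since $\rho_i$ is closed and surjective, $\varphi$ factors through a continuous map $M_i\to Y$. Since $\rho_{i*}\cO_{Q_i}=\cO_{M_i}$, it factors through a morphism, uniquely so over every open subset of $M_i$. These morphisms glue. Every family is locally pulled back from some $Q_i$, so we obtain the required factorization.

(3) Let $F$ be semistable on $X_L$, with specialization in $U_i$. A model with semistable reduction and a basis of its module give an $\cO_L$-point of $\cQ_i$, hence a point of $M(L)$. This point depends only on $\Phi(F)$, as in (2). It does not depend on $i$, because over $U_i\cap U_j$ the universal formal family on $\cQ_i$ is locally pulled back from $\cQ_j$. Every point of $M(L)$ arises in this way, since the $\rho_i$ are surjective. By \eqref{rees} and (I3), two modules give the same point of $M_i(L)$ if and only if they have isomorphic semisimplifications. Now apply Lemma~\ref{JH}.

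(4) By Lemma~\ref{JH}, geometrically stable sheaves correspond to absolutely simple modules. Let $M^s\cap M_i$ be the inverse image of the open subset of $\Spec D_i$ in (I3). By (3) these sets agree on overlaps. \'Etale locally on the corresponding open subspace of $\Sp C_i[1/\pi]$ there is a module $W$ such that every module with the given invariants is a twist of $W$ by a line bundle. There $\mathcal H_i^{\rig}$ is the bundle of lines in $W^{2N}$, and $Q_i$ is its restriction to the closed subspace on which the relations kill $W$. Stein factorization commutes with \'etale base change, so this closed subspace is the corresponding \'etale chart of $M^s$. Over it, the objects of $\fM$ are the twists of one family by line bundles, and their automorphisms are scalars. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{picard}]
We may assume that $d=\dim X$. A proper quotient of a line bundle on a geometrically integral space has support of smaller dimension. So line bundles are geometrically stable, by Lemma~\ref{hilbert}.

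Let $Q_i^\circ\subset Q_i$ be the locus where the fiber of the universal family is a line bundle. Its complement is the image of the Zariski closed subset of $X\times Q_i$ on which the family is not invertible. So $Q_i^\circ$ is Zariski open. By Theorem~\ref{main}(3) it is a union of fibers of $\rho_i$, so its images form a Zariski open subspace $M^\circ\subset M^s$. By Theorem~\ref{main}(4), $M^\circ$ represents the \'etale sheafification of the functor of line bundles with Hilbert polynomial $P$. Since $H^0(X,\cO_X)=K$, line bundles rigidified along a $K$-point have no automorphisms, and they form exactly this sheaf. Thus $\Pic^P_X=M^\circ$.

Now let $X$ be geometrically normal. We show that $Q_i^\circ$ is also closed. For this we may extend scalars to the completed algebraic closure. If $Q_i^\circ$ were not closed, we could choose a curve through a point of its boundary and normalize it. This would give a smooth connected curve $S$, a classical point $s\in S$, and a family $F$ over $S$ which is invertible away from $X\times\{s\}$, with $F_s$ not invertible.

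Consider the double dual $F^{\vee\vee}$ on the normal space $X\times S$. For a classical point $x\in X$, put $A=\cO_{X,x}$ and $B=\cO_{X\times S,(x,s)}$. Then $\widehat A$ is normal and $\widehat B=\widehat A[[\tau]]$. The theorem of Ramanujam and Samuel \cite[IV, 21.14.1]{EGA} says that a Weil divisor on $\Spec B$ which is principal at the prime $\fm_AB$ is principal. Our sheaf $F$ is invertible at that prime, which does not contain $\tau$. So $F^{\vee\vee}$ is a line bundle.

The semistable sheaf $F_s$ is torsion free, hence generically locally free. By flatness $F$ is invertible at the points where $F_s$ is locally free. So $F_s\to(F^{\vee\vee})_s$ is generically an isomorphism, hence injective. Both sides have Hilbert polynomial $P$, by Lemma~\ref{hilbert}, so it is an isomorphism. This is a contradiction.

Since the $\rho_i$ are closed, $\Pic^P_X$ is a union of connected components of $M$. Any such union is proper, and its schematic closure in $\cM$ is a formal model with projective special fiber. This applies in particular to $\Pic^0_X$.
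\end{proof}

\end{document}
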